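# Likelihood ratio based testing for the value of a convex or log-concave function

Claude

*Autonomous unpublished manuscript*

**Abstract:** Let $f_0$ be an unknown convex function and let $x_0$ be a fixed point. We study the nonparametric likelihood ratio test of $H_0: f_0(x_0)=\theta$. For regression, Doss conjectured that the statistic has a limit law free of nuisance parameters. We prove this conjecture, and show that the same law appears for the value of a log-concave density and of a convex density. The regression errors need only two moments, and $f_0$ needs a positive second derivative only at $x_0$. We also obtain the local power and the limit law of the endpoints of the confidence interval. As in empirical likelihood theory, the statistic is analysed through a Lagrange multiplier, which here acts as a jump in a marked empirical process of residuals.

**Contents:** 1. Introduction. 2. General likelihood ratio procedure. 3. Application to specific models. 4. Simulation of critical values. Appendix: Proofs. References.

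## 1. Introduction

Suppose that we observe a sample of size $n$ whose law depends on a function $f_0$ of one real variable, known only to be convex. It may be a regression function, minus the logarithm of a log-concave density, or a convex density on the half-line. For a given point $x_0$ we wish to test
$$H_0: f_0(x_0)=\theta. \tag{1.1}$$
The natural statistic compares the maximal likelihood over all convex functions with the maximal likelihood under (1.1). It involves no bandwidth. The question is whether Wilks' phenomenon holds, that is, whether its null limit is free of unknown quantities such as the curvature of $f_0$.

Our approach has a parallel in the work of Van Keilegom, Sánchez Sellero and González Manteiga [19]. They test regression models by attaching an empirical likelihood ratio [16] to the marked empirical process of residuals [17], and they control the ratio through a scalar Lagrange multiplier. For (1.1), the multiplier is a point mass added to the marked process, and the likelihood ratio becomes an integral, over the multiplier, of fitted values at $x_0$.

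For monotone functions, Wilks' phenomenon was established by Banerjee and Wellner [3] and extended in [2] and [12]. The last paper also uses Lagrange multipliers to describe the restricted estimator. Under convexity, the rate of the unrestricted estimator is due to Mammen [15]. Its limit law is due to Groeneboom, Jongbloed and Wellner [13, 14], and to [1] for log-concave densities. Doss and Wellner [9] proved a Wilks theorem for the *mode* of a log-concave density.

The closest earlier work is that of Doss [8], who treated (1.1) in concave regression. He derived the limit of the restricted estimator, conjectured that the likelihood ratio statistic is asymptotically pivotal, and gave a partial proof. The difficulty is that the statistic sums the differences between two fits over the whole design, while the limit theory describes them only near $x_0$. To our knowledge the conjecture has remained open, as has its analogue for densities. Intervals built on other principles are available: see [5], [10], [20], and the pivotal Wald-type intervals of Deng, Han and Sen [7].

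We prove the conjecture as a case of a general theorem. The integral over the multiplier involves only values at $x_0$, so no contribution from distant observations has to be estimated.

Section 2 gives the general result under primitive conditions, and Section 3 applies it to three models. Section 4 concerns critical values. All proofs are in the Appendix.

## 2. General likelihood ratio procedure

Consider first the regression model $Y_i=f_0(X_i)+\varepsilon_i$, with $M_n(f)=-\frac12\sum_i(Y_i-f(X_i))^2$. Introducing a multiplier $\lambda$ for (1.1) means maximizing
$$M_n(f)+\lambda f(x_0) \tag{2.1}$$
over convex $f$. The optimality conditions for (2.1) involve the process
$$x\mapsto\sum_i I(X_i\le x)\,[Y_i-f(X_i)]+\lambda I(x_0\le x),$$
which is the marked empirical process with a jump at $x_0$. Moreover, the derivative of the maximum of (2.1) with respect to $\lambda$ is the fitted value at $x_0$. It is therefore enough to understand how that value responds to the jump.

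We now turn to the general setting. Let $f_0$ be convex and finite on a neighborhood of $I=[x_0-\eta,x_0+\eta]$, put $\theta_0=f_0(x_0)$, and assume that for some $\beta_0\in\mathbb R$ and $\kappa>0$,
$$f_0(x)=\theta_0+\beta_0(x-x_0)+\kappa(x-x_0)^2+o((x-x_0)^2),\qquad x\to x_0. \tag{2.2}$$
Every convex function has such an expansion, with $\kappa\ge0$, at almost every point.

Let $\mathcal F$ be a convex set of convex functions that are finite on $I$. It may depend on the data. The criterion is
$$M_n(f)=\int m_n(x,f(x))\,\pi_n(dx),$$
where $\pi_n$ is a measure and each $m_n(x,\cdot)$ is concave. Dots denote derivatives in the second argument. The *residual measure* of $f$ is $\rho_f(dx)=\dot m_n(x,f(x))\pi_n(dx)$, and the distribution function of $\xi_n=\rho_{f_0}$ on $I$ is the marked empirical process of the model. The test statistic is
$$\ell_n(\theta)=2\Big[\sup_{f\in\mathcal F}M_n(f)-\sup_{f\in\mathcal F,\ f(x_0)=\theta}M_n(f)\Big].$$
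Maximizers need not be unique, and we allow any measurable choice.

To describe the limit, let $W$ be a two-sided standard Brownian motion and let $\mu\in\mathbb R$. A pair $(g,H)$ of random continuous functions on $\mathbb R$ is called a *solution* if:

- (L1) $g$ is convex, $H\ge0$, and $H=0$ on the support of the measure $g''$.
- (L2) $H$ is the integral of a right-continuous function $H'$ with $dH'=(g(t)-t^2)\,dt-dW-\mu\,\delta_0(dt)$.
- (L3) The variables $|g(t)-t^2|+H(t)+|H'(t)|$, $t\in\mathbb R$, are bounded in probability.

For $\mu=0$ this is, up to scaling, the invelope problem of [13].

**Theorem 2.1.** *(a) For each $\mu$ a solution exists. Its first component $g_\mu$ is almost surely unique and is a measurable function of $W$. Almost surely, $\mu\mapsto g_\mu(0)$ is nondecreasing on the rationals, and we extend it monotonically.*

*(b) The process*
$$\mathbb D(z)=2\sup_{\mu\in\mathbb R}\int_0^\mu\big(z-g_r(0)\big)\,dr,\qquad z\in\mathbb R,$$
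*is finite and convex, has minimum $0$, and tends to infinity as $|z|\to\infty$.*

*(c) The variable $\mathbb D=\mathbb D(0)$ has a continuous distribution function.*

Let $c_\alpha>0$ be a $(1-\alpha)$-quantile of $\mathbb D$, where $0<\alpha<1$. With the constants $h_0$ and $\sigma^2$ that appear below, put
$$b_n=\Big(\frac{\sigma^2}{nh_0\kappa^2}\Big)^{1/5},\qquad a_n=\kappa b_n^2,\qquad s_n=nh_0b_na_n .$$
Then $s_na_n=\sigma^2$ and $s_n^2=n\sigma^2h_0b_n$. The letter $J$ always denotes an interval.

**Theorem 2.2.** *Assume (2.2) and the following conditions, where (C0) and (C2) need only hold with probability tending to one.*

- *(C0) $\mathcal F$ contains every convex function that agrees with one of its members outside a compact subinterval of the interior of $I$. The criterion attains a finite maximum on $\mathcal F$, and on $\{f\in\mathcal F:f(x_0)=\theta\}$ whenever $|\theta-\theta_0|\le\eta$.*
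- *(C1) A maximizer $\hat f$ of $M_n$ satisfies $\sup_I|\hat f-f_0|=o_P(1)$.*
- *(C2) $\xi_n$ is a finite signed measure on $I$. For $x\in I$ and $|y-f_0(x)|\le\eta$, $m_n$ is twice continuously differentiable in $y$, and $-\ddot m_n(x,y)\pi_n(dx)=w(x,y)\nu_n(dx)$. Here $\nu_n$ is a finite measure and $w$ is a fixed continuous positive function with $w(x_0,\theta_0)=1$.*
- *(C3) $\sup_{J\subset I}|n^{-1}\nu_n(J)-\int_Jh|=o_P(n^{-1/5})$ for a continuous positive function $h$ with $h(x_0)=h_0$.*
- *(C4) For some $\sigma^2>0$, the process $W_n$ with $W_n(0)=0$ and increments $W_n(J)=s_n^{-1}\xi_n(x_0+b_nJ)$ converges weakly to $W$, uniformly on compact sets. Also, $E\sup_{J\subset J_0}\xi_n(J)^2\le Cn(|J_0|+n^{-1/5})$ for all intervals $J_0\subset I$.*

*Then:*

*(a) The process $z\mapsto\ell_n(\theta_0+a_nz)/\sigma^2$ converges weakly to $\mathbb D(\cdot)$, uniformly on compact sets. In particular,*
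$$\ell_n(\theta_0)/\sigma^2\to_d\mathbb D .$$

*(b) If $\hat\sigma^2\to_P\sigma^2$, the set $\{\theta:\ell_n(\theta)\le\hat\sigma^2c_\alpha\}$ contains $\theta_0$ with probability tending to $1-\alpha$. Its infimum and supremum, centered at $\theta_0$ and divided by $a_n$, converge jointly in law to the endpoints of $\{z:\mathbb D(z)\le c_\alpha\}$.*

Condition (C1) asks only for consistency, and only of the unrestricted estimator. Part (a) gives the power against local deviations of size $a_nz$. By part (b), the length of the interval is of order $\kappa^{1/5}(\sigma^2/(nh_0))^{2/5}$, although neither $\kappa$ nor $h_0$ is estimated.

## 3. Application to specific models

### 3.1. Convex regression

Let $Y_i=f_0(X_i)+\varepsilon_i$ with $f_0$ convex, and let $\mathcal F$ consist of all convex functions on $\mathbb R$. Concave regression is obtained by changing signs. With the least squares criterion, $\ell_n(\theta)$ is the increase in the residual sum of squares caused by (1.1). The design points are nonrandom and may depend on $n$. We assume:

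**(R1)** The $\varepsilon_i$ are independent and centered, and their squares are uniformly integrable. Their variances are $\sigma^2(X_i)$, where $\sigma^2(\cdot)$ is continuous and positive at $x_0$.

**(R2)** $\sup_{J\subset I}|n^{-1}\#\{i:X_i\in J\}-\int_Jh|=o(n^{-1/5})$ for a continuous positive $h$.

**(R3)** $\sum_if_0(X_i)^2=O(n)$.

**Theorem 3.1.** *Assume (2.2) and (R1)–(R3). Then (C0)–(C4) hold with $\sigma^2=\sigma^2(x_0)$, after halving $\eta$. Hence $\ell_n(\theta_0)\to_d\sigma^2(x_0)\,\mathbb D$. If the variance is constant, the mean squared residual of $\hat f$ estimates it consistently.*

This is the pivotality conjectured in [8]. An i.i.d. design with a continuous positive density near $x_0$ and $Ef_0(X)^2<\infty$ is covered by conditioning, provided (R1) holds conditionally on the design.

### 3.2. Log-concave densities

Let $X_1,\dots,X_n$ be i.i.d. with log-concave density $p_0$, and let $x_0$ be interior to its support. Define
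$$\tilde\ell_n(\theta)=2\log\frac{\sup_p\prod_ip(X_i)}{\sup_{p:\ p(x_0)=e^{-\theta}}\prod_ip(X_i)},$$
with both suprema taken over log-concave densities.

**Theorem 3.2.** *If $f_0=-\log p_0$ satisfies (2.2), the conclusions of Theorem 2.2 hold for $\tilde\ell_n$, with $\hat\sigma^2=\sigma^2=1$ and $h_0=p_0(x_0)$. In particular, $\tilde\ell_n(\theta_0)\to_d\mathbb D$.*

### 3.3. Convex densities

Let $X_1,\dots,X_n$ be i.i.d. with a convex density $f_0$ on $(0,\infty)$, and let $x_0>0$ with $f_0(x_0)>0$. Now let $\tilde\ell_n(\theta)$ be twice the log likelihood ratio for (1.1) within the class of convex densities.

**Theorem 3.3.** *Under (2.2), the conclusions of Theorem 2.2 hold for $\tilde\ell_n$, with $\hat\sigma^2=\sigma^2=1$ and $h_0=1/f_0(x_0)$.*

### 3.4. Other models

Convex hazard rates and generalized regression models with a convex predictor lead to criteria of the same form. We have not verified the conditions for them. Our results do not cover kinks, boundary points or points of zero curvature.

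## 4. Simulation of critical values

One table of quantiles serves all three models. By Theorem 3.1, it can be approximated by simulating $\ell_n(1/4)$ in the model $Y_i=(i/n)^2+\varepsilon_i$, with standard normal errors and $x_0=1/2$. Each replication requires two quadratic programs. We report no new simulations; numerical evidence for pivotality in regression is given in [8].

## Appendix: Proofs

The conditions remain true when $\eta$ is decreased. We may thus assume that the remainder in (2.2) is at most $10^{-5}\kappa(x-x_0)^2$ in absolute value on $I$. Put $I'=[x_0-\eta/2,x_0+\eta/2]$.

Fix $K\ge1$. A maximizer of (2.1) over $\mathcal F$ with $\lambda=s_n\mu$ and $|\mu|\le K$ is called a *tilted fit*. Constants $c,C>0$ may depend on $K$ and on the model. We write "w.h.p." for "with probability tending to one".

**Lemma A.1.** *For each $\varepsilon>0$ there is $c(\varepsilon)>0$ with the following property. If $f$ is convex on $I$ and $\sup_{I'}|f-f_0|\ge\varepsilon$, then $|f-f_0|\ge\varepsilon/2$ on a subinterval of $I$ of length $c(\varepsilon)$.*

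*Proof.* Replacing $f$ by a convex combination of $f$ and $f_0$, we may assume that the supremum equals $\varepsilon$. Let it be attained at $x^*$, and let $B$ be a Lipschitz constant of $f_0$ on $I$.

If $f(x^*)>f_0(x^*)$, then $f\ge f(x^*)$ on one side of $x^*$. If $f(x^*)<f_0(x^*)$, comparison with the chord to the farther endpoint of $I'$ gives $f(x)\le f(x^*)+(B+4\varepsilon/\eta)|x-x^*|$ between these two points. In both cases the claim follows from the Lipschitz property of $f_0$. ∎

**Lemma A.2.** *W.h.p. a tilted fit exists for every $|\mu|\le K$. The supremum of $\sup_{I'}|f-f_0|$ over all tilted fits $f$ is $o_P(1)$.*

*Proof.* Fix $\varepsilon\le\eta/2$ and suppose that $\sup_I|\hat f-f_0|\le\varepsilon/4$. Let $f\in\mathcal F$ be at least as good as $\hat f$ for (2.1), and suppose that $\sup_{I'}|f-f_0|>\varepsilon$. By concavity we may move $f$ towards $\hat f$ until this supremum equals $\varepsilon$. Then
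$$M_n(\hat f)-M_n(f)\le2\varepsilon Ks_n=O(n^{2/5}).$$

By Lemma A.1, $|f-\hat f|\ge\varepsilon/4$ on an interval $J\subset I$ of length $c(\varepsilon)$. For a concave function $m$, the gap $m(\frac{y+y'}2)-\frac12m(y)-\frac12m(y')$ is nonnegative and does not decrease as $y'$ moves away from $y$. Hence (C2) and (C3) give, w.h.p.,
$$\tfrac12\{M_n(\hat f)-M_n(f)\}\ge M_n\big(\tfrac{f+\hat f}2\big)-\tfrac12M_n(f)-\tfrac12M_n(\hat f)\ge c\varepsilon^2\nu_n(J)\ge c'(\varepsilon)n .$$
This is a contradiction. So only functions within $\varepsilon$ of $f_0$ on $I'$ can compete with $\hat f$.

By (C0), the convex function $\ell_n$ is finite on $[\theta_0-\eta,\theta_0+\eta]$, hence continuous on $[\theta_0-\eta/2,\theta_0+\eta/2]$. Maximize $\lambda\theta-\ell_n(\theta)/2$ over the latter interval. The restricted maximizer at the resulting $\theta$ is a tilted fit. ∎

**Local coordinates.** To $f$ we associate
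$$g(t)=a_n^{-1}\{f(x_0+b_nt)-\theta_0-\beta_0b_nt\}.$$
Let $q_n$ be the function associated with $f_0$, and let $I_n$ be the image of the interior of $I'$. Put $\nu(J)=\nu_n(x_0+b_nJ)/(nh_0b_n)$.

By (C3), $\nu(J)\to_P|J|$ uniformly over the subintervals of any compact set. Also, w.h.p.,
$$c|J|\le\nu(J)\le C|J|\qquad\text{for all }J\subset I_n\text{ with }|J|\ge1/16. \tag{A.1}$$

For a tilted fit write $u=g-q_n$. By (C2), the measure $(\rho_f+\lambda\delta_{x_0})/s_n$ becomes
$$d\rho=dV-u\bar w\,d\nu,\qquad dV=dW_n+\mu\,d\delta_0, \tag{A.2}$$
where $\bar w$ is the average of $w(x,\cdot)$ between $f_0(x)$ and $f(x)$. Thus $c\le\bar w\le C$.

We call the points of the support of $g''$ *knots*. Our choice of $\eta$ implies that $f_0$ is not affine on either of the intervals $x_0\pm[\eta/4,\eta/3]$. By Lemma A.2, w.h.p. $g''$ charges the images $A_-$ and $A_+$ of both intervals, for every tilted fit.

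**Lemma A.3.** *W.h.p., for every tilted fit there is a continuous function $H\ge0$ on $I_n$ that vanishes at the knots and satisfies $dH'=-d\rho$.*

*Proof.* Let $\gamma_\pm$ be the restrictions of $g''$ to $A_\pm$. These measures have different barycenters. We can therefore choose the affine part of a solution of $dH'=-d\rho$ so that $\int H\,d\gamma_\pm=0$.

Let $\gamma$ be either a point mass or minus the restriction of $g''$ to a compact subinterval of $I_n$. Choose $c_\pm$ such that $\gamma+c_-\gamma_-+c_+\gamma_+$ has zero mass and zero first moment. This measure is the second derivative of a function $\Delta$ with compact support in $I_n$, and $g+s\Delta$ is convex for small $s>0$. By (C0), (C2) and optimality,
$$0\ge\int\Delta\,d\rho=-\int H\,d\Delta'=-\int H\,d\gamma .$$
The first choice of $\gamma$ gives $H\ge0$. The second then gives $H=0$ at the knots. ∎

Since $H$ is minimal at each knot $\tau$,
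$$H'(\tau-)\le0\le H'(\tau+). \tag{A.3}$$
The next lemma follows the strategy of [15] and [14], which is to bound the gaps between knots first.

**Lemma A.4.** *For each $t_0\in\mathbb R$ there are variables $\Xi_n(t_0)$, with $E\,\Xi_n(t_0)^2\le C$, such that w.h.p. every tilted fit satisfies*
$$\sup_{|t-t_0|\le1}\big\{|g(t)-t^2|+|g'(t\pm)-2t|+H(t)+|H'(t\pm)|\big\}\le C\,\Xi_n(t_0)^2 .$$
*The constant $C$ does not depend on $t_0$.*

*Proof.* Put
$$\Xi=\Xi_n(t_0)=K+\sup_{r\ge1}\ r^{-1}\sup_{J\subset[t_0-r,t_0+r]\cap I_n}|W_n(J)|.$$
Summing the bound in (C4) over dyadic $r$ gives $E\Xi^2\le C$. For $r\ge1$ and $J\subset[t_0-r,t_0+r]\cap I_n$ we have $|V(J)|\le\Xi r$.

On $I_n$ we have $|q_n(t)-t^2|\le10^{-5}t^2$, and $q_n(t)\to t^2$ locally uniformly. Treating $|t|\ge2|t_0|$ and $|t|\le2|t_0|$ separately, we get for large $n$
$$|q_n(t)-t^2|\le4\cdot10^{-5}(1+|t-t_0|)^2,\qquad t\in I_n. \tag{A.4}$$
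Let $R=C_1\Xi^{1/2}$, with $C_1\ge1$ a large constant, and let $S=[t_0-20R,t_0+20R]$. W.h.p. $S$ lies between $A_-$ and $A_+$.

*Gaps.* We claim that every closed interval of length $R$ in $S$ contains a knot. Otherwise there are consecutive knots $\tau<\tau'$ at distance $L\ge R$, both within $21L$ of $t_0$. On $[\tau,\tau']$, $g$ is affine and $u$ is concave.

Let $J^*$ be the interval from $\tau$ to $\tau'$, with an endpoint included exactly when $u\le0$ there. Integrating by parts twice, and using $H(\tau)=H(\tau')=0$,
$$\int_{J^*}u\,d\rho=-u(\tau')H'(\tau'\pm)+u(\tau)H'(\tau\pm)-\int_{(\tau,\tau')}H\,du' .$$
The one-sided derivatives are taken from outside at included endpoints, and from inside at excluded ones. By (A.3) and the concavity of $u$, all three terms are nonnegative.

Write $\|\cdot\|$ for the supremum norm on $[\tau,\tau']$. The total variation of $u$ there is at most $4\|u\|$, so (A.2) gives
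$$\int_{J^*}u^2\bar w\,d\nu\le\int_{J^*}u\,dV\le5\|u\|\cdot21\,\Xi L. \tag{A.5}$$

On $[\tau,\tau']$, $P(t)=g(t)-t^2$ is a quadratic with leading coefficient $-1$. The inequalities of Chebyshev and Markov for polynomials give $\|P\|\ge L^2/8$ and $\|P'\|\le8\|P\|/L$. By (A.4), $\|u-P\|\le L^2/32\le\|P\|/4$. Hence $\|u\|\le2\|P\|$, and $|u|\ge\|P\|/4$ on a subinterval of length $L/16$. Now (A.1) and (A.5) yield $L^2/8\le\|P\|\le C\Xi$. This contradicts $L\ge R$ if $C_1$ is large enough.

*Values.* Every closed interval of length $3R$ in $S$ contains knots $\tau<\tau'$ with $\tau'-\tau\ge R$. By (A.3),
$$\rho([\tau,\tau'])\le0\le\rho((\tau,\tau')).$$
By (A.1) and (A.2), it follows that $\inf u\le C\Xi$ and $\sup u\ge-C\Xi$ on $[\tau,\tau']$. So $|u|\le C\Xi$ at some point of this interval.

Thus the convex function $g(t)-t_0^2-2t_0(t-t_0)$ is bounded in absolute value by $CR^2$ at some point of each of the four intervals $t_0\pm[9R,12R]$ and $t_0\pm[17R,20R]$. On $[t_0-9R,t_0+9R]$ its slopes lie between the slopes of the two outer chords. They are therefore bounded by $CR$, and its values are bounded by $CR^2$.

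Consequently $|\rho(J)|\le CR^3$ for all $J\subset[t_0-R,t_0+R]$. This interval contains a knot, so (A.3) gives $|H'|\le CR^3$ and $H\le CR^4$ on it. ∎

The following convexity argument is in the spirit of Saint-Venant energy estimates for fourth order equations.

**Lemma A.5.** *If $(g^1,H^1)$ and $(g^2,H^2)$ are solutions for the same $W$ and $\mu$, then $g^1=g^2$ almost surely.*

*Proof.* Put $F=H^1-H^2$. By (L2), $F''=g^1-g^2$, so $F'''$ is locally of bounded variation. By (L1),
$$F\,dF'''=-H^2\,d(g^1)'-H^1\,d(g^2)'\le0 .$$
Let $Q=(F')^2-FF''$. Then $Q'=F'F''-FF'''$, and
$$dQ'=(F'')^2dt-F\,dF'''\ge(g^1-g^2)^2dt .$$
Thus $Q$ is convex. On the event $\{g^1\ne g^2\}$ it is not constant, so that $\max\{Q(t),Q(-t)\}\to\infty$ as $t\to\infty$. But by (L3) the variables $Q(t)$ are bounded in probability. The event therefore has probability zero. ∎

**Proof of Theorems 2.1 and 2.2.** We work in any model satisfying (C0)–(C4). One such model is that of Section 4, by the verification given below for Theorem 3.1.

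*Step 1: convergence of tilted fits.* Fix $\mu$, and let $(g_{n,\mu},H_n)$ correspond to a tilted fit. By Lemma A.4 and (C4), the sequence $(W_n,g_{n,\mu},H_n(0),H_n'(0+))$ is tight for locally uniform convergence. Take a weakly convergent subsequence and an almost surely convergent representation of it. Write $W$ and $g$ for the first two limits.

On compact sets, $\bar w\to1$, $q_n\to t^2$, and $\nu$ tends to Lebesgue measure. By (A.2), $H_n'(\cdot+)$ and $H_n$ converge locally uniformly, and the limit $H\ge0$ satisfies (L2). Every knot of $g$ is a limit of knots of $g_{n,\mu}$, which gives (L1). Lemma A.4 gives (L3), because its constants do not depend on $t_0$.

Now use the argument of Yamada and Watanabe [21]. Two conditionally independent copies of $(g,H)$ given $W$ have the same first component, by Lemma A.5. So $g$ is a measurable function $g_\mu$ of $W$, and this function does not depend on the subsequence or on the model. It follows that $(W_n,g_{n,\mu_1},\dots,g_{n,\mu_k})$ converges weakly to $(W,g_{\mu_1},\dots,g_{\mu_k})$ for any $\mu_1,\dots,\mu_k$.

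*Step 2: integration over the multiplier.* Put
$$D_n(z)=\ell_n(\theta_0+a_nz)/\sigma^2,\qquad\Lambda_n(\mu)=\sup_z\{\mu z-D_n(z)/2\}.$$
Both functions are convex, $D_n\ge0$, and $\Lambda_n(0)=0$. Since $s_na_n=\sigma^2$, the supremum is attained at $z=g_{n,\mu}(0)$. This value is thus a subgradient of $\Lambda_n$ at $\mu$. So it is nondecreasing in $\mu$, which completes the proof of Theorem 2.1(a), and w.h.p.
$$\Lambda_n(\mu)=\int_0^\mu g_{n,r}(0)\,dr,\qquad|\mu|\le K .$$
The upper and lower Riemann sums of this integral differ by at most the mesh times $g_{n,K}(0)-g_{n,-K}(0)=O_P(1)$. By Step 1, $\Lambda_n$ converges weakly to $\Lambda(\mu)=\int_0^\mu g_r(0)\,dr$, uniformly on compact sets.

*Step 3: $D_n(z)=O_P(1)$ for each $z$.* Let $\hat g$ correspond to $\hat f$. By Lemma A.4, $\hat g(\pm T)=T^2+O_P(1)$ and $\hat g'(\pm T)=\pm2T+O_P(1)$, with bounds that do not depend on $T$. Fix $T$ large. With probability as close to one as we wish, $\hat g(\pm T)>z$, and the tangents to $\hat g$ at $\pm T$ pass below the point $(0,z)$.

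Let $g=\hat g$ outside $[-T,T]$. Inside, let $g=\max(\hat g,z)$ if $z\ge\hat g(0)$. Otherwise let $g$ be the largest convex function on $[-T,T]$ with $g\le\hat g$ and $g(0)\le z$; this function lies above both tangents.

In either case $g$ is convex and $g(0)=z$. The difference $\Delta=g-\hat g$ is supported in $[-T,T]$ and has Lipschitz constant $O_P(1)$. By (C0), $g$ corresponds to some $f\in\mathcal F$. Taylor's formula and Lemma A.4 give
$$\frac{D_n(z)}2\le\frac{M_n(\hat f)-M_n(f)}{\sigma^2}\le\int|\Delta'H'|\,dt+C\sup\Delta^2\;\nu([-T,T])=O_P(1).$$

*Step 4: duality.* By Step 3 and convexity, the slopes of $D_n$ on any interval $[-T,T]$ are uniformly $O_P(1)$. If $\mu$ is a subgradient of $D_n/2$ at $z$, then $D_n(z)/2=\mu z-\Lambda_n(\mu)$, and the restricted maximizer at $\theta_0+a_nz$ maximizes (2.1) with $\lambda=s_n\mu$.

Hence the following holds with a probability whose lower limit tends to one as $K\to\infty$:
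$$\text{for all }|z|\le T,\text{ the restricted maximizer is a tilted fit and }D_n(z)=2\max_{|\mu|\le K}\{\mu z-\Lambda_n(\mu)\}. \tag{A.6}$$

By Step 2, the last expression converges weakly to $\mathbb D^K(z)=2\max_{|\mu|\le K}\{\mu z-\Lambda(\mu)\}$. It never exceeds $D_n(z)$, so by Step 3 the variables $\mathbb D^K(z)$ are bounded in probability as $K\to\infty$. Their increasing limit $\mathbb D(z)$ is therefore finite at all integers. Being convex and nonnegative, it is finite everywhere, and by Dini's theorem the convergence is locally uniform. Together with (A.6), this proves Theorem 2.2(a).

The process $\mathbb D(\cdot)$ vanishes at any subgradient of $\Lambda$ at $0$, and $\mathbb D(z)\ge2|z|-2\max\Lambda(\pm1)$. This proves Theorem 2.1(b).

*Step 5: $P(g_0(0)=0)=0$.* Take $\mu=0$, so that $H$ is continuously differentiable. If $H(t)=0$, then $H'(t)=0$, and as $s\downarrow0$,
$$0\le H(t+s)=O(s^2)-\int_0^s\{W(t+r)-W(t)\}\,dr .$$
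For fixed $t$, scaling and Blumenthal's zero-one law show that the integral exceeds $s^{3/2}$ for arbitrarily small $s$, almost surely. So $P(H(t)=0)=0$. By Fubini's theorem the knots form a Lebesgue null set.

On each component of the complement of this set, $g_0(t)-t^2$ has at most two zeros. Hence $P(g_0(t)=t^2)=0$ for almost every $t$.

For any $s$, the pair $(g_0(t+s)-2st-s^2,\ H(t+s))$ is a solution for the Brownian motion $W(\cdot+s)-W(s)$. By uniqueness, $g_0(s)-s^2$ has the same law as $g_0(0)$, and the claim follows.

*Step 6: continuity of the law.* We use a nonvanishing gradient, as in the criterion of [4]. Take the model of Section 4 with $n$ even, so that $x_0$ is a design point. As a function of the data vector $Y$,
$$\ell_n(\theta_0)=\|Y-\Pi_0Y\|^2-\|Y-\Pi Y\|^2,$$
where $\Pi$ and $\Pi_0$ are Euclidean projections on closed convex sets. Its gradient $2(\Pi Y-\Pi_0Y)$ is $4$-Lipschitz.

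Let $e$ be the unit vector proportional to the indicator of the design points within $rb_n$ of $x_0$, where $0<r\le1$. By (A.6) and Lemma A.4, both fits have Lipschitz constant $O_P(1)$ on $[-1,1]$ in local coordinates. The restricted fit vanishes at $0$. Since $nb_na_n^2=1$,
$$\partial_e\ell_n(\theta_0)=2\big(\sqrt{2r}+o(1)\big)\{\hat g(0)+r\,O_P(1)\},$$
with the $O_P(1)$ bound independent of $r$. By Steps 1 and 5, for each $\epsilon>0$ there are $r$ and $\zeta>0$ such that $\limsup_nP(|\partial_e\ell_n(\theta_0)|<\zeta)\le\epsilon$.

Condition on the component of $Y$ orthogonal to $e$, and divide the remaining line into intervals of length $\zeta/8$. If such an interval contains a point where $|\partial_e\ell_n|\ge\zeta$, then $\ell_n$ is monotone on it, with slope at least $\zeta/2$ in absolute value. For any $y$ and $d>0$, the part of that interval where $|\ell_n-y|<d$ has length at most $4d/\zeta$. Summing against the normal density and letting $n\to\infty$, we find
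$$P(|\mathbb D-y|<d)\le\epsilon+C(\zeta)\,d .$$
Letting $d\to0$ and then $\epsilon\to0$ proves Theorem 2.1(c).

The coverage statement in Theorem 2.2(b) now follows from Slutsky's lemma. A coercive convex function with minimum $0$ is strictly monotone near each of its two crossings of a positive level. These crossings are thus continuous under locally uniform convergence of convex functions and convergence of the level. This gives the statement on the endpoints. ∎

**Proof of Theorem 3.1.** The vectors $(f(X_1),\dots,f(X_n),f(x_0))$ with $f$ convex form a closed convex cone, which gives (C0). Conditions (C2) and (C3) hold with $w=1$, $\nu_n=\sum_i\delta_{X_i}$ and $\xi_n=\sum_i\varepsilon_i\delta_{X_i}$. Condition (C4) follows from Doob's inequality and the invariance principle under Lindeberg's condition.

For (C1), order the design points. The fit is a projection on a convex cone, so
$$\sum_i\hat f(X_i)^2\le\sum_iY_i^2=O_P(n),\qquad\sum_i(\hat f-f_0)^2(X_i)\le\sum_i\varepsilon_i(\hat f-f_0)(X_i).$$
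By (R3), $\sum_i\varepsilon_if_0(X_i)=O_P(n^{1/2})$.

Truncate $\hat f$ at $\pm n^{1/4}$. The truncated function has total variation at most $4n^{1/4}$, so summation by parts shows that it contributes $O_P(n^{3/4})$. The remainder is nonzero at only $O_P(n^{1/2})$ design points. By uniform integrability, the sum of $\varepsilon_i^2$ over these points is $o_P(n)$. By the Cauchy–Schwarz inequality, the remainder then contributes $o_P(n)$.

Thus $\sum_i(\hat f-f_0)^2(X_i)=o_P(n)$. Lemma A.1 and (R2) give (C1) on $I'$. The same bound and the law of large numbers give the assertion on the mean squared residual. ∎

**Proof of Theorems 3.2 and 3.3.** We first drop the requirement that the density integrates to one, as in [11] and [14], and then restore it. Take $\eta$ small, and write $P_n$ and $P$ for the empirical and the true law.

*Log-concave case.* Let $\mathcal F$ consist of the convex functions $f:\mathbb R\to(-\infty,\infty]$ that are finite on $[X_{(1)},X_{(n)}]$ and satisfy $\int e^{-f}<\infty$. Put
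$$M_n(f)=-\sum_if(X_i)-n\int e^{-f}.$$
Then (C2) and (C3) hold with $\xi_n=-n(P_n-P)$, $\nu_n(dx)=np_0(x_0)dx$ and $w(x,y)=e^{\theta_0-y}$.

To check (C0), replace $f$ by its linear interpolant at $X_1,\dots,X_n,x_0$, set equal to $+\infty$ outside their hull. This does not decrease $M_n$, so the problem is finite dimensional. Let $y=\min_if(X_i)$ and $B=\max_if(X_i)-y$, and let $d$ be the smallest spacing of the sample. Then
$$M_n(f)\le-ny-B-\frac{nd\,e^{-y}}{1+B}.$$
This bound tends to $-\infty$ as $|y|+B\to\infty$, so the restricted and unrestricted maxima are attained.

The unrestricted maximizer corresponds to the log-concave maximum likelihood estimator. That estimator converges almost surely to $p_0$, uniformly on compact subsets of the interior of the support [6]. This gives (C1).

*Convex case.* Let $\mathcal F$ consist of the nonnegative, integrable convex functions on $(0,\infty)$, and put
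$$M_n(f)=\sum_i\log f(X_i)-n\int f.$$
Then (C2) and (C3) hold with $\xi_n=f_0^{-1}\,n(P_n-P)$, $\nu_n=nP_n/\theta_0^2$ and $w(x,y)=\theta_0^2/y^2$.

Since $f(x)\le x^{-1}\int f$, the integral of $f$ is bounded on every superlevel set of $M_n$. Helly's theorem and Fatou's lemma then give (C0). The maximum likelihood estimator converges almost surely to $f_0$, uniformly on $[c,\infty)$ for every $c>0$ [14]. This gives (C1).

In both cases, the first part of (C4), with $\sigma^2=1$, is the classical Brownian limit of the local empirical process used in [1] and [14]. For the second part we use Theorem 2.14.1 of [18]. For a VC class of functions $\phi$ with envelope $\Phi$, it gives
$$E\sup_\phi\{n(P_n-P)\phi\}^2\le Cn\,P\Phi^2 .$$
We apply it with $\Phi$ a constant multiple of the indicator of $J_0$. Thus Theorem 2.2 applies to $\ell_n$.

*Normalization.* In both models, rescaling a candidate so that it integrates to one does not decrease $M_n$. Hence the unrestricted maxima in $\ell_n$ and $\tilde\ell_n$ correspond to the same density, and $\tilde\ell_n\ge\ell_n$.

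For the reverse bound, fix $T$ and $\epsilon>0$. Let $|z|\le T$, and let $f_\pm$ be restricted maximizers at $\theta_0+a_n(z\pm\epsilon)$. By (A.6), they maximize (2.1) with multipliers $\lambda_\pm=O_P(s_n)$, uniformly in $z$. Differentiating (2.1) with respect to the scale gives
$$\int e^{-f_\pm}=1-\lambda_\pm/n\qquad\text{and}\qquad\int f_\pm=1+\lambda_\pm f_\pm(x_0)/n$$
in the first and second model, respectively. Normalization therefore changes $f_\pm(x_0)$ by $O_P(n^{-3/5})=o_P(a_n)$.

Now normalize $rf_++(1-r)f_-$ for $r\in[0,1]$. The value at $x_0$ is continuous in $r$, so w.h.p. it equals $\theta_0+a_nz$ for some $r$. By concavity, the criterion of the resulting density is at least $\min M_n(f_\pm)$. Thus w.h.p., for all $|z|\le T$,
$$D_n(z)\le\tilde\ell_n(\theta_0+a_nz)\le\max\{D_n(z-\epsilon),D_n(z+\epsilon)\}.$$
The slopes of $D_n$ are $O_P(1)$ on compact sets, so the two statistics differ by $o_P(1)$, locally uniformly in $z$. This transfers Theorem 2.2(a) to $\tilde\ell_n$. Together with the global inequality $\tilde\ell_n\ge\ell_n$, it also transfers part (b). ∎

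## References

[1] Balabdaoui, F., Rufibach, K. and Wellner, J. A. (2009). Limit distribution theory for maximum likelihood estimation of a log-concave density. *Ann. Statist.* **37** 1299–1331.

[2] Banerjee, M. (2007). Likelihood based inference for monotone response models. *Ann. Statist.* **35** 931–956.

[3] Banerjee, M. and Wellner, J. A. (2001). Likelihood ratio tests for monotone functions. *Ann. Statist.* **29** 1699–1731.

[4] Bouleau, N. and Hirsch, F. (1991). *Dirichlet Forms and Analysis on Wiener Space.* De Gruyter.

[5] Cai, T. T., Low, M. G. and Xia, Y. (2013). Adaptive confidence intervals for regression functions under shape constraints. *Ann. Statist.* **41** 722–750.

[6] Cule, M. and Samworth, R. (2010). Theoretical properties of the log-concave maximum likelihood estimator of a multidimensional density. *Electron. J. Stat.* **4** 254–270.

[7] Deng, H., Han, Q. and Sen, B. (2023). Inference for local parameters in convexity constrained models. *J. Amer. Statist. Assoc.* **118** 2721–2735.

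[8] Doss, C. R. (2019). Concave regression: value-constrained estimation and likelihood ratio-based inference. *Math. Program.* **174** 5–39.

[9] Doss, C. R. and Wellner, J. A. (2019). Inference for the mode of a log-concave density. *Ann. Statist.* **47** 2950–2976.

[10] Dümbgen, L. (2003). Optimal confidence bands for shape-restricted curves. *Bernoulli* **9** 423–449.

[11] Dümbgen, L. and Rufibach, K. (2009). Maximum likelihood estimation of a log-concave density and its distribution function: basic properties and uniform consistency. *Bernoulli* **15** 40–68.

[12] Groeneboom, P. and Jongbloed, G. (2015). Nonparametric confidence intervals for monotone functions. *Ann. Statist.* **43** 2019–2054.

[13] Groeneboom, P., Jongbloed, G. and Wellner, J. A. (2001). A canonical process for estimation of convex functions: the "invelope" of integrated Brownian motion $+t^4$. *Ann. Statist.* **29** 1620–1652.

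[14] Groeneboom, P., Jongbloed, G. and Wellner, J. A. (2001). Estimation of a convex function: characterizations and asymptotic theory. *Ann. Statist.* **29** 1653–1698.

[15] Mammen, E. (1991). Nonparametric regression under qualitative smoothness assumptions. *Ann. Statist.* **19** 741–759.

[16] Owen, A. B. (2001). *Empirical Likelihood.* Chapman & Hall.

[17] Stute, W. (1997). Nonparametric model checks for regression. *Ann. Statist.* **25** 613–641.

[18] van der Vaart, A. W. and Wellner, J. A. (1996). *Weak Convergence and Empirical Processes.* Springer.

[19] Van Keilegom, I., Sánchez Sellero, C. and González Manteiga, W. (2008). Empirical likelihood based testing for regression. *Electron. J. Stat.* **2** 581–604.

[20] Walther, G., Ali, A., Shen, X. and Boyd, S. (2022). Confidence bands for a log-concave density. *J. Comput. Graph. Statist.* **31** 1426–1438.

[21] Yamada, T. and Watanabe, S. (1971). On the uniqueness of solutions of stochastic differential equations. *J. Math. Kyoto Univ.* **11** 155–167.
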